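# A low-degree barrier and a faster algorithm for strongly stochastically transitive matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $n\times n$ strongly stochastically transitive (SST) matrix can be estimated from one comparison per pair with squared Frobenius error $O(n\log^2 n)$. The best known polynomial-time rate is $n^{7/6}$, up to logarithms, and a statistical–computational gap has been conjectured since 2016. We prove this conjecture in the low-degree model of computation: for an absolute constant $\delta>0$, every estimator of degree at most $n^\delta$ has worst-case error at least $n^{1+\delta}$. We also give a polynomial-time estimator with error $n^{13/12}$, up to logarithms. Both results hold as well for bi-isotonic matrices with two unknown permutations.

## 1. Introduction

We consider two models for an unknown $M\in[0,1]^{n\times n}$.

* **Bi-isotonic model.** After unknown permutations of its rows and of its columns, $M$ is nondecreasing along every row and column. We observe independent $Y_{ij}\sim\mathrm{Bernoulli}(M_{ij})$.
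* **SST model.** Here $M_{ij}=1-M_{ji}$ is the probability that player $i$ beats player $j$. In some unknown order of the players, each row dominates the previous one entrywise. We observe independent $Y_{ij}\sim\mathrm{Bernoulli}(M_{ij})$ for $i<j$, and set $Y_{ji}=1-Y_{ij}$ and $Y_{ii}=1/2$.

The loss is $\|\hat M-M\|_F^2$.

### Previous results

Shah, Balakrishnan, Guntuboyina and Wainwright [2] showed that the minimax risk in the SST model lies between $cn$ and $Cn\log^2n$. Their optimal estimator searches over all permutations. The bi-isotonic rate is also $n$, up to logarithms [5]. The known polynomial-time rates, up to logarithms, are as follows.

| Authors | Rate | Observations per entry |
|---|---|---|
| Shah et al. [2] | $n^{3/2}$ | one |
| Mao, Pananjady, Wainwright [5] | $n^{5/4}$ | Poisson(1) |
| Liu, Moitra [6] | $n^{7/6+o(1)}$ | $n^{o(1)}$ |
| Pilliat, Carpentier, Verzelen [7] | $n^{7/6}$ | Poisson(1) |

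A computational gap was conjectured in [3, 4]; see the survey [9]. The gap is known to disappear when one permutation is known [6], when only the columns are assumed monotone [7], and when $M$ takes boundedly many values [8]. The planted-clique bound of [3] concerns adaptivity, not worst-case risk. The low-degree bounds of [13] concern feature matching and seriation. To my knowledge, no low-degree or reduction-based bound on the worst-case risk above the minimax rate was known in either model.

### New results

**Theorem 1 (gap).** There is an absolute constant $\delta>0$ such that the following hold in both models for all large $n$.

(a) If every entry of $\hat M$ is a polynomial in $Y$ of degree at most $n^\delta$, then $\sup_M\mathbb E\|\hat M-M\|_F^2\ge n^{1+\delta}$.

(b) There are an explicit matrix $M^0$ and priors $P,Q$ on the model with these properties. Under $Q$, $\|M-M^0\|_F^2\le n$. Under $P$, $\|M-M^0\|_F^2\ge n^{1+\delta}$ with probability $1-o(1)$. Uniformly over polynomials $g$ of degree at most $n^\delta$,
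$$|\mathbb E_Pg(Y)-\mathbb E_Qg(Y)|\le o(1)\sqrt{\operatorname{Var}_Qg(Y)}.$$

**Theorem 2 (algorithm).** In both models, a randomized polynomial-time estimator satisfies
$$\sup_M\mathbb E\|\hat M-M\|_F^2\le Cn^{13/12}\log^Cn$$
for an absolute constant $C$. The same holds if the Bernoulli noise is replaced by centered $O(1)$-sub-Gaussian noise.

Theorem 2 also covers Poisson(1) sampling. Keep the first observation of each entry, put $0$ if there is none, and rescale.

**Scope.** Theorem 1 is an unconditional statement about polynomials. By (b), any estimator with risk $o(n^{1+\delta})$ distinguishes $P$ from $Q$, by thresholding $\|\hat M-M^0\|_F$. The gap therefore holds for all polynomial-time estimators if the low-degree prediction is correct for this pair. I do not prove that it is, and the general low-degree conjecture has counterexamples [14]. The constant $\delta$ is very small, and the exact exponent remains open.

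### Techniques and related work

Our arguments have two parallels in the treatment of monotone regression by Müller, Reeve, Cannings and Samworth [1]. Their procedure makes only one-sided claims, certifies all of them simultaneously using averages over comparable points, and propagates them through the order. Their lower bounds perturb a hidden set of cells on an antichain, where monotonicity imposes no constraint.

Our algorithm likewise certifies many one-sided claims simultaneously, though here the order must itself be certified. It also uses ordered partitions and change points, as in [5, 6, 7], and a corner decomposition related to the peeling lemma of [9]. The gain in rate comes from second- and fourth-moment tests.

Our hard prior also perturbs a hidden set of cells, on all antidiagonals at once. The perturbation is visible through counts of small trees, so we add a faint *monotone mask* that cancels those counts. This is moment matching in the spirit of [12]. We analyze it by the cumulant method of Schramm and Wein [10], in the two-prior form of [11].

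## 2. Proof of Theorem 1

We first work with a $Dr\times Dr$ matrix and independent observations, where $D$ is large. Divide the rows into $D$ *bands* of size $r$, and likewise the columns. Let $a(x)\in\{1,\dots,D\}$ be the band of a row or column $x$. A *cell* is a row band times a column band. If a vector $w$ is indexed by cells and $f=(x,y)$ is an entry, then $w_f$ denotes its value on the cell containing $f$. Put
$$\rho=D^{-1/2},\qquad h=\frac1{20D},\qquad \mu=D^{13/16},\qquad \alpha=\frac{\mu}{\sqrt r}.$$
Thus $\mu h\le D^{-3/16}$. Let $Z$ be the set of nonnegative integer vectors indexed by cells whose coordinates sum to at most $9$. Then $|Z|\le(D^2+1)^9$.

### 2.1 Two tools

**Lemma 3.** There are absolute constants $C,U\ge1$ and a finitely supported random vector $(t,(u_z)_{z\in Z})$ such that:

1. $t$ is an integer in $[0,D^C]$, and $0\le u_z\le U$;
2. $u$ is a function of $t$;
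3. all mixed moments of degree at most $10$ agree with those of a vector with independent coordinates in which every $u_z$ is Poisson(1).

*Proof.* The mean of an integrable random vector lies in the convex hull of its values. By Carathéodory's theorem, some finitely supported law on the nonnegative integers has the first ten moments of Poisson(1). Take $|Z|$ independent copies and apply Carathéodory's theorem to all monomials of degree at most $10$. This gives a random vector $u=u(\omega)$ with the required moments, where $\omega\in\{0,\dots,p-1\}$ and $p\le(|Z|+1)^{10}$.

Now use Prouhet's digit-sum construction. Given $\omega$, draw $d_0,\dots,d_{10}\in\{0,\dots,p-1\}$ uniformly subject to $\sum d_i\equiv\omega\pmod p$, and put $t=\sum d_ip^i$. Then $t$ determines $\omega$. Any ten of the digits are jointly independent of $\omega$, so $\mathbb E[t^j\mid\omega]=\mathbb Et^j$ for $j\le10$. ∎

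**Lemma 4.** Let $S$ be a $0/1$ vector indexed by cells, and let $\lambda\ge1$. There is $c\in\mathbb R^Z$ with $\|c\|_1\le C_1|Z|\alpha\lambda^{10}$, where $C_1$ is absolute, such that every polynomial $\phi$ of degree at most $9$ satisfies
$$\sum_{z\in Z}c_z\phi(z)=-\alpha\int_0^\lambda\phi(sS)\,ds.$$

*Proof.* Newton's formula gives $\phi(w)=\sum_{z\in Z}\prod_i\binom{w_i}{z_i}\,\nabla^z\phi(0)$. The forward difference $\nabla^z\phi(0)$ is a combination of values of $\phi$ on $Z$ with total absolute weight at most $2^9$. For $w=sS$ with $0\le s\le\lambda$, the product of binomial coefficients is at most $(\lambda+9)^9$ in absolute value. Integrate over $s$. ∎

### 2.2 The priors

Draw the following independently:

* a Bernoulli($\rho$) variable for each cell, forming a vector $S$;
* a Bernoulli($\alpha$) mark $\xi_x$ for each row and each column $x$;
* a copy $(t(x),u(x))$ of the vector in Lemma 3 for each row and each column $x$.

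Let $\Lambda=20U^2|Z|$. For $\|c\|_1\le1$ and $f=(x,y)$, define
$$H^c_f=\sum_{z\in Z}(z_f+c_zS_f)\,u_z(x)u_z(y)+\Lambda\,(t(x)+t(y)).$$
The sum over $z$ is at most $\Lambda/2$ in absolute value. Hence, within a band, the rows of $H^c$ are nondecreasing in $t(x)$, and rows with equal $t(x)$ coincide. The same holds for columns.

Fix an absolute constant $C_0\ge2$ so that $K=D^{C_0}$ satisfies $K\ge C_1|Z|\mu$, $|H_f^c|\le K$ and $|H^c_f-H^0_f|\le K\|c\|_1$. Assume $r\ge K^{1400}$, and set
$$\eta=K^{-33},\qquad N^c=\frac{\eta}{\sqrt r}H^c,\qquad \sigma=\frac{K^{-32}}{\sqrt r}.$$
From now on $c=c(S)$ is the vector from Lemma 4 with $\lambda=\mu h/\eta$. Then
$$\|c\|_1\le \frac{K^{331}}{\sqrt r}\le1,\qquad |N^0_f|,|N^c_f|\le\sigma,\qquad |N^c_f-N^0_f|\le\sigma\|c\|_1.\tag{1}$$
Define
$$M^0_f=\frac12+\frac{a(x)+a(y)}{10D},\qquad X_f=hS_f\xi_x\xi_y+2\sigma(\xi_x+\xi_y).$$
The two priors are
$$Q:\ M=M^0+N^0,\qquad\qquad P:\ M=M^0+X+N^{c}.$$

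Under both priors, all entries lie in $[1/2,3/4]$ and $M$ belongs to the bi-isotonic model. Under $P$, order the rows lexicographically by $(a(x),\xi_x,t(x))$. Moving to a higher band adds at least $2h$ to $M^0$, while $X+N^c$ varies by at most $h+6\sigma\le 2h$. Within a band, a mark adds at least $2\sigma$ to $X$, which covers the variation of $N^c$. Rows with the same band and mark are ordered by $t$. Columns are treated in the same way. Under $Q$, omit the marks.

For an entry $f_0=(x_0,y_0)$, let $P_{f_0}$ be $P$ conditioned on $S_{f_0}=\xi_{x_0}=\xi_{y_0}=1$.

**Proposition 5.** Let $P^*$ be $P$ or any $P_{f_0}$. For all large $D$, every polynomial $g$ of degree at most $D^{1/100}$ satisfies
$$|\mathbb E_{P^*}g(Y)-\mathbb E_Qg(Y)|\le CD^{-1/400}\sqrt{\operatorname{Var}_Qg(Y)}.$$

### 2.3 Cumulants

If $P^*=P_{f_0}$, call $x_0$ and $y_0$ *roots*. If $P^*=P$, there are no roots. View a set $B$ of entries as a simple bipartite graph. Write $e=|B|$ for its number of edges, $v=v(B)$ for its number of non-root vertices, and $k=k(B)$ for its number of components without a root.

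For a random matrix $A$, write $A^B=\prod_{f\in B}A_f$. The joint cumulant of $(A_f)_{f\in B}$ is
$$\kappa_B(A)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B'\in\pi}\mathbb EA^{B'},\tag{2}$$
where $\pi$ ranges over the partitions of $B$. The absolute values of the coefficients sum to at most $e^{2e}$.

Let $\Delta_S(B)$ be $\kappa_B(M)$ under $P^*$ given $S$, minus $\kappa_B(M)$ under $Q$. In this subsection, all moments are conditional on $S$. By independence,
$$\Delta_S(B)=\kappa_B(X)+\kappa_B(N^c)-\kappa_B(N^0).$$

**Lemma 6.** If $B$ is disconnected, then $\Delta_S(B)=0$. If $B$ is connected, then
$$|\Delta_S(B)|\le2e^{3e}\,r^{-v/2}D^{-k/2-e/16}\prod_{f\in B}(S_f+\rho).$$

*Proof.* Given $S$, the variables at different vertices are independent. This proves the first claim. Now let $B$ be connected, so that $k\le 1$.

Expand $X^B$. Choosing a term $2\sigma\xi_x$ or $2\sigma\xi_y$ on an edge omits at most one vertex, which costs at most a factor $1/\alpha$ in the expectation. Since $4\sigma/(\alpha h)\le K^{-31}$,
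$$\alpha^vh^e\prod_{f\in B}S_f\ \le\ \mathbb EX^B\ \le\ \alpha^vh^e\prod_{f\in B}(S_f+K^{-31}).\tag{3}$$
This holds for every edge set. Every partition has $\sum_{B'}v(B')\ge v$, so (2) gives
$$|\kappa_B(X)|\le e^{2e}r^{-v/2}\mu^vh^e\prod_{f\in B}(S_f+\rho).\tag{4}$$
Replacing one factor at a time in (2), and using (1), gives
$$|\kappa_B(N^c)-\kappa_B(N^0)|\le e^{3e}\|c\|_1\sigma^e.\tag{5}$$
We will use the inequality $K^{-e}\le D^{-1/2-e/16}\rho^e$. There are three cases.

*Case 1: $B$ contains a root or a cycle.* Then $v\le e$, so $\mu^vh^e\le D^{-3e/16}$. This is at most $D^{-k/2-e/16}$, because either $k=0$ or $e\ge4$. Also $\|c\|_1\sigma^e\le r^{-v/2}K^{-e}$. Now apply (4) and (5).

*Case 2: $B$ is a tree without roots and $e\ge11$.* Then $v=e+1$, and
$$\mu^vh^e\le D^{(13-3e)/16}\le D^{-1/2-e/16},\qquad \|c\|_1\sigma^e\le r^{-v/2}K^{331-32e}\le r^{-v/2}K^{-e}.$$
Again apply (4) and (5).

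*Case 3: $B$ is a tree without roots and $e\le10$.* By connectivity, every partition with at least two parts has $\sum v(B')\ge v+1$. Hence (2) and (3) give
$$\kappa_B(X)=\alpha^{e+1}h^e\prod_{f\in B}S_f+O(r^{-v/2}K^{-30}).\tag{6}$$

By Lemma 3, we may compute $\kappa_B(N^c)$ as if $t$ and the $u_z$ were independent, with $u_z$ Poisson(1). Then $H^c$ is a sum of independent matrices, and their cumulants add.

For each $z$, the joint cumulant of the products $u_z(x)u_z(y)$, $(x,y)\in B$, equals $1$. To see this, use the Leonov–Shiryaev formula [15]. It writes this cumulant as a sum over those partitions of the $2e$ factors that link all $e$ products together. Each partition contributes the product of the cumulants of its parts. A linking partition has at most $e+1$ parts. By independence, each part must lie at a single vertex. So the only contribution has one part at each of the $e+1$ vertices, and all cumulants of Poisson(1) equal $1$.

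It follows that
$$\kappa_B(N^c)-\kappa_B(N^0)=\Big(\frac{\eta}{\sqrt r}\Big)^e\sum_{z\in Z}\Big[\prod_{f\in B}(z_f+c_zS_f)-\prod_{f\in B}z_f\Big].$$
The sum equals $\sum_zc_z\phi(z)+O(\|c\|_1^2)$, where $\phi(w)=\sum_{f\in B}S_f\prod_{f'\in B\setminus\{f\}}w_{f'}$. This polynomial has degree at most $9$, and $\phi(sS)=es^{e-1}\prod_fS_f$. Lemma 4 therefore gives $\sum_zc_z\phi(z)=-\alpha\lambda^e\prod_fS_f$. Since $\eta\lambda/\sqrt r=\alpha h$ and $\|c\|_1^2\le K^{-38}/\sqrt r$,
$$\kappa_B(N^c)-\kappa_B(N^0)=-\alpha^{e+1}h^e\prod_{f\in B}S_f+O(r^{-v/2}K^{-38}).$$
The main term cancels the one in (6). For large $D$, what remains is at most $r^{-v/2}K^{-e}$. ∎

### 2.4 Proof of Proposition 5

For an edge set $\gamma$, put
$$w_\gamma=\mathbb E_S\sum_{\pi}\prod_{B\in\pi}\Delta_S(B),$$
where $\pi$ ranges over the partitions of $\gamma$, and $w_\emptyset=1$. A moment is the sum over partitions of products of cumulants. Therefore
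$$\mathbb E_{P^*}M^\beta=\sum_{\gamma\subseteq\beta}w_\gamma\,\mathbb E_QM^{\beta\setminus\gamma}.$$

Since $Y$ is binary, we may take $g$ multilinear. Then $\mathbb E[g(Y)\mid M]=g(M)$, and so
$$\mathbb E_{P^*}g(Y)-\mathbb E_Qg(Y)=\sum_{\gamma\ne\emptyset}w_\gamma\,\mathbb E_Q\partial^\gamma g(M).$$
Given $M$, the terms of the expansion $g(Y)=\sum_\gamma\partial^\gamma g(M)(Y-M)^\gamma$ are orthogonal. Also $M_f(1-M_f)\ge1/6$. By Jensen's inequality,
$$\operatorname{Var}_Qg(Y)\ge\sum_{\gamma\ne\emptyset}6^{-|\gamma|}\big(\mathbb E_Q\partial^\gamma g(M)\big)^2.$$
By Cauchy–Schwarz, it remains to prove
$$\sum_{1\le|\gamma|\le D^{1/100}}6^{|\gamma|}w_\gamma^2=O(D^{-1/200}).\tag{7}$$

Let $e,v,k$ now refer to $\gamma$. Let $j$ be the number of cells met by $\gamma$, excluding the cell of $f_0$ if there are roots. Let $b$ be the number of bands met by $\gamma$ that contain no root.

We claim that $b\le j+k$. Form the graph whose nodes are the bands met by $\gamma$ and whose edges are these $j$ cells, and merge the root bands into one node. Each component avoiding that node contains the image of a root-free component of $\gamma$, so there are at most $k$ of them. Counting the edges of a spanning forest proves the claim.

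A partition of $\gamma$ into connected parts has $\sum v(B)\ge v$ and $\sum k(B)\ge k$. There are at most $e^e$ partitions. Moreover, $\mathbb E_S\prod_{f\in\gamma}(S_f+\rho)\le3^e\rho^j$. Lemma 6 thus gives
$$w_\gamma^2\le(6e^4)^{2e}\,r^{-v}D^{-k-j-e/8}\le(6e^4)^{2e}\,r^{-v}D^{-b}D^{-e/8}.$$

List the edges of $\gamma$. Record which endpoints coincide with each other or with a root, and which share a band with each other or with a root. There are at most $(e+1)^{4e}$ such patterns. Each pattern determines $v$ and $b$, and is realized by at most $r^vD^b$ sets. So the sum in (7) is at most
$$\sum_{1\le e\le D^{1/100}}(Ce^{12}D^{-1/8})^e\le\sum_{e\ge1}(CD^{-1/200})^e.$$
This proves (7). ∎

### 2.5 Conclusion

Fix an entry $f$ and let $g=\hat M_f-M^0_f$ have degree at most $D^{1/100}$.

* If $\mathbb E_Qg^2\ge h^2/16$, then $\mathbb E_Q(\hat M_f-M_f)^2\ge(h/4-\sigma)^2\ge h^2/64$.
* Otherwise Proposition 5 gives $\mathbb E_{P_f}g\le h/2$. Under $P_f$ we have $M_f-M_f^0\ge h$, and the conditioning event has $P$-probability $\rho\alpha^2$. Hence $\mathbb E_P(\hat M_f-M_f)^2\ge\rho\alpha^2h^2/4$.

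In both cases the two risks sum to at least $\rho\alpha^2h^2/4$. Summing over $f$,
$$\mathbb E_P\|\hat M-M\|_F^2+\mathbb E_Q\|\hat M-M\|_F^2\ge\frac{(Dr)^2\rho\alpha^2h^2}{4}=\frac{Dr\cdot D^{1/8}}{1600}.\tag{8}$$

Under $Q$, we have $\|M-M^0\|_F^2\le(Dr\sigma)^2\le Dr$. Under $P$, Chernoff's bound shows that with probability $1-o(1)$, at least $\rho D^2/2$ cells have $S=1$ and every band has at least $\alpha r/2$ marks. In that event,
$$\|M-M^0\|_F^2\ge Dr\cdot D^{1/8}/3200.\tag{9}$$

Given $n$, take the largest $D$ with $2DK^{1400}\le n$, and put $r=\lfloor n/(2D)\rfloor$. Then $D\ge n^{\delta_0}$ for an absolute $\delta_0>0$, and $n/4\le Dr\le n/2$.

For the bi-isotonic model, pad $M$ with zeros. For the SST model, use
$$\begin{pmatrix}1/2&M&1\\1-M^{\mathsf T}&1/2&1\\0&0&1/2\end{pmatrix},$$
where numbers denote constant blocks. Its rows are totally ordered because $M\ge1/2$. In both models the additional observations are independent of the original ones and have a fixed law. Averaging a polynomial over them preserves its mean and does not increase its degree, variance or risk. Theorem 1 now follows from (8), (9) and Proposition 5, with $\delta=\delta_0/100$. ∎

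## 3. The algorithm

Notation is reset from here on, and $n$ is large. Let $J=\lceil\log_2n\rceil$. A number is *dyadic* if it equals $2^k$ for an integer $|k|\le J$.

A *run* maintains a set of live rows and a set of live columns, each with an ordered partition into *blocks*. Initially, a fair coin makes each index in $\{1,\dots,n\}$ either a live row or a live column, and there is one block of each kind. Thus the live entries are independent, even in the SST model.

A run has $2J+1$ *epochs*. Each epoch is a row phase followed by a column phase. A column phase is a row phase applied to the transpose. The schedule below is fixed in advance and uses at most $N=O(J^5)$ batches per run. Put
$$\epsilon=\frac1{100N},\qquad \tau=\frac{\log^2n}{\epsilon},\qquad \Gamma=200N\tau.$$

**Batches.** At the start of a row phase, each live column independently joins at most one of the phase's batches $B_s$, joining each with probability $\epsilon$. A step that uses $B_s$ reads the entries of the live rows in those columns, and acts on all row blocks simultaneously. Each batch is used in only one step. The columns of all batches are deleted at the end of the phase. Hence no entry is used in two steps of a run.

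**Groups.** Let $c,\ell\ge1$ be dyadic, and put $q=c\ell$. List in order the column blocks whose size at the start of the phase lies in $[c,2c)$. If there are fewer than $\ell$ of them, skip the pair $(c,\ell)$. Otherwise merge them, $\ell$ at a time, into *groups* $Q_1,Q_2,\dots$. Each group has at most $2q$ columns, and all but the last have at least $q$. Put
$$\hat x_i^s(Q)=\frac1{\epsilon\sqrt q}\sum_{j\in Q\cap B_s}Y_{ij}.$$

**Splitting a row block $R$ along a set $S$ of groups.** If $S$ is empty, do nothing. Otherwise use a new batch to compute the scores $|S|^{-1/2}\sum_{Q\in S}\hat x_i^s(Q)$ for $i\in R$. Draw a uniformly shifted grid of spacing $\Gamma$. Delete each row whose score is within $\tau$ of the grid. Partition the remaining rows by grid interval, in increasing order.

**Flagging a group $Q$ for $R$, with parameters $(p,\theta)$.** Use $p$ new batches, numbered $1,\dots,p$. Flag $Q$ if, for some $s$, the values $\hat x_i^s(Q)$, $i\in R$, have range greater than $4\tau$. Also flag it if
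$$\hat T:=\frac1{|R|^2}\sum_{i,i'\in R}\ \prod_{s=1}^p\big(\hat x_i^s(Q)-\hat x_{i'}^s(Q)\big)\ge(\theta/4)^p.$$

**Row phase.** For each pair $(c,\ell)$, apply the following steps to every current row block $R$.

1. *Global step.* Split along all groups.
2. *Jump steps.* Do the following for each dyadic $h\le1$. With a new batch, let $\hat m_g$ be the average of $Y$ over $R\times(Q_g\cap B_s)$, or $0$ if this set is empty. Split along the set consisting of the first four groups, the last four groups, and every other $Q_g$ with $\hat m_{g+3}-\hat m_{g-3}\ge h/8$.
3. *Moment steps.* Do the following for each $p\in\{2,4\}$ and each dyadic $\theta\le1$. Give each block the set $S$ of all groups. Then repeat $J$ times: remove from $S$ the groups not flagged for the block, split the block along $S$, and let its children inherit $S$.

**Output.** Perform $\lceil C\log n\rceil$ runs on the same data, with independent internal randomness. Choose a row order and a column order consistent with the final partitions of all runs, or arbitrary orders if none exist. Let $\hat M$ be the Euclidean projection of $Y$ onto the $[0,1]$-valued matrices that are bi-isotonic in these orders. This is a convex quadratic program, so the whole procedure takes polynomial time.

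## 4. Proof of Theorem 2

For the analysis, relabel rows and columns so that $M$ is nondecreasing in both indices. Write $W=Y-M$. The notation $\lesssim$ hides factors $C\log^Cn$ with $C$ absolute.

### 4.1 Guarantees for single steps

Let $x_i^s(Q)$ be $\hat x_i^s(Q)$ with $M$ in place of $Y$. Put $x_i(Q)=q^{-1/2}\sum_{j\in Q}M_{ij}$ and $\nu=\tau/\sqrt q$. Both $x_i$ and $x_i^s$ are nondecreasing in $i$. Let $\operatorname{rg}_R(Q)$ be the range of $x_i(Q)$ over $i\in R$.

With probability at least $1-n^{-3}$, the following hold throughout all runs.

**(E1)** For all groups, batches and pairs of live rows,
$$\tfrac12|x_i-x_{i'}|-\nu\le|x_i^s-x_{i'}^s|\le2|x_i-x_{i'}|+\nu.$$
Also, $|Q\cap B_s|\ge\epsilon|Q|/2$ whenever $|Q|\ge\tau$.

**(E2)** Each linear form $\sum_{i,Q}w_{iQ}(\hat x_i^s(Q)-x_i^s(Q))$ used below is at most $\tau\|w\|_2$ in absolute value. If $|Q_g|\ge q\ge\tau$, the noise in $\hat m_g$ is at most $\tau/\sqrt{|R|q}$ in absolute value.

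Statement (E1) is Chernoff's bound for the batch assignment. In (E2), the coefficients are determined before the batch is read, so the sub-Gaussian tail bound applies conditionally on the past. There are polynomially many inequalities, and each fails with probability $\exp(-\Omega(\log^2n))$. We work on this event.

**Lemma 7.** All ordered partitions agree with the true order. After a split along $S$, every subset $R'$ of a child satisfies
$$\sum_{Q\in S:\ \operatorname{rg}_{R'}(Q)\ge4\nu}\operatorname{rg}_{R'}(Q)\le4\Gamma\sqrt{|S|}.\tag{10}$$

*Proof.* By (E2), each score is within $\tau$ of its noiseless value. For a retained row, the two lie in the same open grid interval. Noiseless scores are nondecreasing in $i$, so the children are correctly ordered. The noiseless scores of the first and last rows of $R'$ differ by at most $\Gamma$. By (E1), each group in (10) contributes at least $\operatorname{rg}_{R'}(Q)/(4\sqrt{|S|})$ to this difference. The other groups contribute nonnegative amounts. ∎

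**Lemma 8.** Suppose $\nu\le\theta/100$ and $\theta^p\sqrt{|R|}\ge(100\tau)^p$.

(a) If $|R|^{-2}\sum_{i,i'\in R}|x_i(Q)-x_{i'}(Q)|^p\ge\theta^p$, then $Q$ is flagged.

(b) If $\operatorname{rg}_R(Q)\le\theta/24$, then $Q$ is not flagged.

*Proof.* Let $T$ be $\hat T$ with $x^s$ in place of $\hat x^s$. Suppose all $p$ observed ranges are at most $4\tau$. Then the ranges of the $x^s$ are at most $6\tau$. Replace $x^s$ by $\hat x^s$ for $s=1,\dots,p$ in turn. Each change is a linear form as in (E2), with coefficients at most $2(6\tau)^{p-1}/|R|$ in absolute value. Hence
$$|\hat T-T|\le 2p\,6^{p-1}\tau^p/\sqrt{|R|}\le(\theta/8)^p.$$

In (a), we may assume this bound, since otherwise $Q$ is flagged for its range. The $p$ factors in each term of $T$ have the same sign, and $p$ is even. By (E1) and Minkowski's inequality, $T\ge(\theta/2-\nu)^p\ge(\theta/3)^p$. Thus $\hat T\ge(\theta/4)^p$.

In (b), (E1) bounds the range of each $x^s$ by $\theta/8$. So the observed ranges are at most $4\tau$, and $\hat T\le2(\theta/8)^p<(\theta/4)^p$. ∎

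### 4.2 Corners

Write $\bar M(A,B)$ for the average of $M$ over $A\times B$, and put
$$V(R,C)=\sum_{i\in R,\,j\in C}(M_{ij}-\bar M(R,C))^2.$$
An *upper corner* of $R\times C$ is a set $A\times B$, where $A$ and $B$ are nonempty final segments of $R$ and $C$. A *lower corner* uses initial segments.

A corner is a *row corner* if $|A|/|R|\le|B|/|C|$. Its *height* is $|\bar M(A,B)-\bar M(R,B)|$, and its *weight* is $|A||B|$ times its squared height. Let $\omega_{\rm row}(R,C)$ be the largest weight of a row corner. Define column corners and $\omega_{\rm col}$ by transposition.

**Lemma 9.** $V(R,C)\le8(1+\log n)^2\max\{\omega_{\rm row}(R,C),\omega_{\rm col}(R,C)\}$.

*Proof.* Subtract a constant so that $\bar M(R,C)=0$. Let $\Omega$ be the maximum of $|A||B|\bar M(A,B)^2$ over all corners. The entry in the $a$-th last row and $b$-th last column is at most the average over the $a\times b$ upper corner. So its positive part has square at most $\Omega/(ab)$. Lower corners control the negative parts in the same way. Summing gives $V\le2(1+\log n)^2\Omega$.

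By symmetry, assume that the maximum is attained at an upper row corner $A\times B$. Write
$$\bar M(A,B)=[\bar M(A,B)-\bar M(R,B)]+[\bar M(R,B)-\bar M(R,C)].$$
The brackets are the heights of the row corner $A\times B$ and of the column corner $R\times B$. One of these corners has weight at least $\Omega/4$. ∎

### 4.3 What one phase achieves

**Proposition 10.** Consider a row phase. Let $\mathcal R$ and $\mathcal C$ be families of disjoint row sets and disjoint column sets. Suppose each member lies in a block at the start of the phase and contains more than half of that block. Suppose also that each $R\in\mathcal R$ lies in one block at the end of the phase. Then
$$\sum_{R\in\mathcal R,\,C\in\mathcal C}\omega_{\rm row}(R,C)\lesssim n^{13/12}.$$

*Proof.* Choose a heaviest row corner $A\times B$ for each pair $(R,C)$. Corners of height below $1/n$ have total weight at most $1$. Classify the others as upper or lower, and by the dyadic numbers $r,c,a,b,h$ obtained by rounding down, respectively,
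$$|R|,\quad\text{the size of the starting block containing }C,\quad|A|,\quad|B|,\quad\text{the height}.$$
There are $O(J^5)$ classes. Fix a class of upper corners. The argument for lower corners is its mirror image.

Put $\alpha=a/r$ and $\beta=b/c$. Then $\alpha,\beta\le1$ and $\alpha\le8\beta$. If the class has $F$ members, put $L=Fabh^2/n$. Its total weight is at most $16nL$. We must show that $L\lesssim n^{1/12}$, so assume $L\ge n^{1/12}$.

**Step 1: counting along columns.** Fix $C$, and let $B^*$ consist of its last $\min(2b,|C|)$ columns. Each member of the class with this $C$ has $\bar M(A,B^*)-\bar M(R,B^*)\ge h/2$. The sets $R$ lie in distinct ordered blocks, and $i\mapsto\bar M(\{i\},B^*)$ is nondecreasing with values in $[0,1]$. So there are at most $2/h$ such members. At most $n/c$ sets $C$ occur. Therefore
$$L\le2\alpha\beta rh.\tag{11}$$

**Step 2: finding informative groups.** At most $n/r$ sets $R$ occur. Fix one that occurs in $k_0\ge Fr/n$ members, so that $L\le k_0\alpha bh^2$. Let $A_0$ consist of its last $a$ rows, and define
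$$u(j)=\bar M(A_0,\{j\}),\qquad m(j)=\bar M(R,\{j\}).$$
Both functions are nondecreasing, and $u\ge m$.

Let $C_1,C_2,\dots$ be the starting column blocks with size in $[c,2c)$. Each of the $k_0$ members lies in a different block $C_t$. This block satisfies $\sum_{C_t}(u-m)\ge bh$ and contains a column $j$ with $u(j)\ge m(j)+h$.

Choose the largest dyadic $\ell\ge1$ such that $C_{t+\ell-1}$ exists and $m\le m(j)+h/2$ on $C_{t+1}\cup\dots\cup C_{t+\ell-1}$. On these later blocks $u-m\ge h/2$. Hence each of $C_t,\dots,C_{t+\ell-1}$ has $\sum(u-m)\ge bh/2$. These blocks meet at most two groups of the grouping $(c,\ell)$. One of them, $Q_g$, therefore satisfies
$$\sum_{Q_g}(u-m)\ge\ell bh/4.\tag{12}$$

The block $C_t$ lies in $Q_{g-1}$ or $Q_g$. Suppose $Q_g$ is not among the first four or last four groups. Then $C_{t+2\ell-1}$ exists and lies no later than $Q_{g+2}$. By maximality of $\ell$,
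$$\min_{Q_{g+3}}m-\max_{Q_{g-3}}m\ge h/2.\tag{13}$$

Each pair $(\ell,g)$ arises from at most $2\ell$ members. So for some $\ell$ we obtain a set $G$ of $k\ge1$ such groups with $k\ell\gtrsim k_0$. Fix this $\ell$, and put $q=c\ell$ and $y=\beta h\sqrt q$. By (12), for each $Q\in G$, the average of $x_i(Q)$ over $A_0$ exceeds its average over $R$ by at least $y/4$. Moreover,
$$L\lesssim k\alpha\beta qh^2=\alpha h\sqrt q\cdot ky=\frac\alpha\beta\,ky^2.\tag{14}$$

By (13), $k\le12/h+8$. Together with (11) and (14), this gives
$$rh\gtrsim n^{1/12},\qquad qh\ge\alpha y\sqrt q\gtrsim n^{1/12}.\tag{15}$$
In particular, $\operatorname{rg}_R(Q)\ge y/4\ge4\nu$ for all $Q\in G$. By (10), whenever the block containing $R$ is split along a set $S\supseteq G$,
$$ky\lesssim\sqrt{|S|}.\tag{16}$$
Throughout the phase, the block containing $R$ has fewer than $2|R|$ rows.

**Step 3: the global and jump steps.** There are at most $2n/q$ groups. The global step, with (14) and (16), gives
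$$L\lesssim\alpha h\sqrt n.\tag{17}$$

Consider the jump step with parameter $h$. By (E2) and (15), each $\hat m_g$ that it uses has noise at most $h/32$. The noiseless values are nondecreasing in $g$ and lie in $[0,1]$. Hence at most $96/h+8$ groups are selected.

For a group satisfying (13), the noiseless increment is at least $h/4$, because $R$ makes up more than half of the current block and every row is nondecreasing. So all of $G$ is selected, and $ky\lesssim h^{-1/2}$. By (14) and $\alpha\le8\beta$,
$$L\lesssim(ky)^2\lesssim\frac1h,\qquad y\gtrsim\frac\beta\alpha L\sqrt h.\tag{18}$$

**Step 4: the moment steps.** We claim that for each $p\in\{2,4\}$,
$$\alpha\lesssim L^{-p}\qquad\text{or}\qquad h\lesssim L^{-(2p+1)/(p-1)}.\tag{19}$$
Let $\theta$ be the largest power of two not exceeding $\min(1,\alpha^{1/p}y/16)$. By (15), $\theta\sqrt q\gtrsim n^{1/24}$. Thus $\theta$ is dyadic and $\nu\le\theta/100$.

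Suppose first that $\theta^p\sqrt r\ge(100\tau)^p$. Let $\tilde R\supseteq R$ be the current block, and let $Q\in G$. Jensen's inequality on $A_0\times R$ gives
$$\frac1{|\tilde R|^2}\sum_{i,i'\in\tilde R}|x_i(Q)-x_{i'}(Q)|^p\ge\frac\alpha8\Big(\frac y4\Big)^p\ge\theta^p.$$
By Lemma 8(a), no group of $G$ is ever removed in the loop with parameters $(p,\theta)$.

Let $S_t$ be the set used in the $t$-th split of this loop. By Lemma 8(b), every group in $S_{t+1}$ has range greater than $\theta/24\ge4\nu$ on the child containing $R$. Then (10) gives
$$|S_{t+1}|\le(96\Gamma/\theta)\sqrt{|S_t|}.$$
Iterating yields $|S_J|\le2(96\Gamma/\theta)^2$, and so $ky\lesssim1/\theta$ by (16). Since $n^{1/12}\le L\lesssim(ky)^2$, we have $\theta<1$. Hence $\theta\ge\alpha^{1/p}y/32$, and $L\lesssim ky^2\lesssim\alpha^{-1/p}$. This is the first alternative in (19).

Suppose instead that $\theta^p\sqrt r<(100\tau)^p$. By (15), again $\theta<1$, so $\alpha^2ry^{2p}\lesssim1$. By (11), $\alpha^2r\gtrsim(\alpha/\beta)L/h$. Using (18),
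$$1\gtrsim(\beta/\alpha)^{2p-1}L^{2p+1}h^{p-1}\gtrsim L^{2p+1}h^{p-1}.$$
This is the second alternative.

**Step 5: combining the bounds.** By (18) and (19), at least one of the following holds:

* $h\lesssim L^{-5}$;
* $\alpha\lesssim L^{-2}$ and $h\lesssim L^{-3}$;
* $\alpha\lesssim L^{-4}$ and $h\lesssim L^{-1}$.

In each case $\alpha h\lesssim L^{-5}$. Now (17) gives $L^6\lesssim\sqrt n$. ∎

### 4.4 From phases to the estimator

**One run.** Call a block at the end of an epoch *stable* if it contains more than half of its ancestor at the start of that epoch. The stable row and column blocks satisfy the hypotheses of Proposition 10 for both phases of the epoch. By Lemma 9, the sum of $V(R,C)$ over stable pairs is $\lesssim n^{13/12}$.

The ancestors of a final block are unstable in at most $J$ epochs. So every pair of final blocks lies inside a stable pair from one of the $2J+1$ epochs. The sum of $V$ over disjoint subrectangles is at most $V$ of the rectangle containing them. Hence, in each run,
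$$\sum_{R,\,C\text{ final}}V(R,C)\lesssim n^{13/12}.\tag{20}$$

**Combining runs.** Given $Y$, a live row or column joins a batch during a run with probability at most $N\epsilon=1/100$. It is deleted in a split with probability at most $2N\tau/\Gamma=1/100$.

Take three rows, and a column whose original index differs from theirs. All four survive a given run with probability at least $2^{-4}\cdot0.92$. With probability at least $1-n^{-3}$, every such quadruple therefore survives some run. The same holds with rows and columns exchanged.

Let $\pi_1(i)$ be the estimated rank of row $i$, and suppose $i'=\pi_1(i)>i$. Among the $i'$ rows of estimated rank at most $i'$, some row has index $i''\ge i'$. This row is placed before $i$. So no run puts $i$ and $i''$ in different final blocks. In any run that $i,i',i''$ all survive, the three rows therefore share a block. The case $i'<i$ is symmetric.

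Thus, for all but at most three columns $j$, the entries $(i,j)$ and $(i',j)$ lie in a common final rectangle $R\times C$ of some run. There,
$$(M_{i'j}-M_{ij})^2\le2(M_{i'j}-\bar M(R,C))^2+2(M_{ij}-\bar M(R,C))^2.$$
Since $\pi_1$ is a bijection, (20) gives
$$\sum_{i,j}(M_{\pi_1(i)j}-M_{ij})^2\le3n+4\sum_{\rm runs}\ \sum_{R,\,C\text{ final}}V(R,C)\lesssim n^{13/12}.$$
The same holds for the column ranks $\pi_2$. The matrix $M'_{ij}=M_{\pi_1(i)\pi_2(j)}$ is feasible in the final projection, and by the triangle inequality $\|M'-M\|_F^2\lesssim n^{13/12}$.

**The projection.** Optimality of $\hat M$ gives
$$\|\hat M-M\|_F^2\le\|M'-M\|_F^2+2\langle W,\hat M-M'\rangle.\tag{21}$$
Arrange all matrices in the estimated orders. Prepend zero rows and columns to reach a size $n'<2n$ that is a power of two, and expand in the orthonormal two-dimensional Haar basis.

For a bi-isotonic matrix with entries in $[0,1]$, each of the three coefficients on a dyadic square of side $s$ is at most $s$ times the oscillation on that square, in absolute value. These oscillations sum to at most $1$ along each of the fewer than $2n'/s$ diagonals of squares. So the coefficients of $\hat M-M'$ have $\ell_1$ norm $O(n\log n)$.

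There are $\exp(O(n\log n))$ choices of two orders, a set of $n$ basis elements, and a point in a $1/2$-net of the unit sphere of their span. By a union bound, with probability at least $1-n^{-3}$, the $n$ largest coefficients of $W$ have $\ell_2$ norm $O(\sqrt{n\log n})$ for all orders simultaneously. Every other coefficient is then $O(\sqrt{\log n})$. Consequently,
$$\langle W,\hat M-M'\rangle\le C\sqrt{n\log n}\,\|\hat M-M'\|_F+Cn\log^{3/2}n.$$
Substituting in (21) gives $\|\hat M-M\|_F^2\lesssim n^{13/12}$. The exceptional events have total probability $O(n^{-3})$, and the loss is always at most $n^2$. This proves Theorem 2. ∎
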